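\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\l{\mathfrak l}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\u{\mathfrak u}
\def\sp{\mathfrak{sp}}
\def\O{\mathbb O}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\rk{\operatorname{rk}}
\def\mult{\operatorname{mult}}
\def\gr{\operatorname{gr}}
\def\alt{\operatorname{alt}}
\def\sgn{\operatorname{sgn}}
\def\Ann{\operatorname{Ann}}
\def\End{\operatorname{End}}
\def\Mat{\operatorname{Mat}}
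\def\Fract{\operatorname{Fract}}
\def\GK{\operatorname{GKdim}}
\def\lan{\langle}
\def\ran{\rangle}

\title{Simple quotients of enveloping algebras without idempotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quotients of the enveloping algebra of a complex semisimple Lie
algebra by its maximal ideals are a classical family of simple
Noetherian rings. We show that they need not be Morita equivalent to
domains. For each $k \ge 1$, we give a simple quotient of
$U(\sp_{4k+2})$ of Goldie rank $2^k$ over which every finitely
generated projective module has rank divisible by $2^k$. These are
simple Noetherian algebras of characteristic zero with zero divisors
but no nontrivial idempotents. They are found by determining, for
every primitive quotient, the group generated by the ranks of its
projective modules.
\end{abstract}

\maketitle

\section{Introduction} \label{S:intro}

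Let $A$ be a simple Noetherian ring. By Goldie's theorem, the ring of
fractions of $A$ is an $r \times r$ matrix ring over a division ring,
and $r = \rk A$ is called the Goldie rank of $A$. A question going
back to Faith asks whether $A$ itself is a matrix ring over a domain,
or at least Morita equivalent to a domain; see \cite{CF}. Zalesskii
and Neroslavskii \cite{ZN} constructed a simple Noetherian ring of
characteristic $2$ with zero divisors but no nontrivial idempotents,
and Stafford \cite{St1} used it to obtain a simple Noetherian ring
that is not Morita equivalent to a domain. Lorenz \cite{Lor} gave
examples in every positive characteristic. All of these come from skew
group rings of finite groups whose order is zero in the ground field,
and we know of no earlier example in characteristic zero.

A principal source of simple Noetherian rings in characteristic zero
is the enveloping algebra $U(\g)$ of a complex semisimple Lie algebra
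$\g$. The Goldie ranks of its primitive quotients $U(\g)/J$ are values
of Joseph's Goldie rank polynomials \cite{Jo1}, and have more recently
been studied through finite $W$-algebras, see \cite{Lo2,LP,Pr}. The
Grothendieck group of projective $U(\g)/J$-modules has been
investigated when $J$ is a minimal primitive ideal, see
\cite{Ho,HP,Po}. In that case the quotient is a domain, so Faith's
question does not arise.

\medskip

In this paper we determine the group generated by the ranks of the
projective modules over any primitive quotient $A = U(\g)/J$. We
deduce that Faith's question has a negative answer in characteristic
zero, and already for simple quotients of $U(\g)$. In the following
account of the paper, $\lambda$ is the dominant parameter of the
central character of $J$, $W_\lambda$ is its stabilizer in the Weyl
group, and $q_J$ is the Goldie rank polynomial of $J$.

\smallskip

Notation and background are collected in Section~\ref{S:prelim}. In
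Section~\ref{S:trans}, we attach to each dominant integral weight
$\mu$ the bimodule $P_\mu$ that represents translation from $\lambda$
to $\lambda+\mu$. It is projective as a right $A$-module, and
Theorem~\ref{T:orbit} says that
\begin{equation} \label{e:orbit}
\rk P_\mu = \sum_{x \in W_\lambda(\lambda+\mu)} q_J(x).
\end{equation}

Section~\ref{S:res} takes place in characteristic $p$. We show in
Proposition~\ref{P:span} that, after inverting $p$, every additive
function on restricted representations with a given central character
is a linear combination of dimensions of translations.

Our first main result is Theorem~\ref{T:ranks} in
Section~\ref{S:ranks}. It says that the rank of every finitely
generated projective $A$-module is an integer combination of the
numbers in \eqref{e:orbit}. It is proved by reducing a projective
module modulo $p$ and applying Proposition~\ref{P:span}.

When $\lambda$ is singular, the orbit sums in \eqref{e:orbit} can have
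a common divisor that the individual terms do not share. We exploit
this in Section~\ref{S:typeC}, where $\g = \sp_{4k+2}$ and $J$ is the
maximal ideal with $\lambda = (1,\dots,1)$. Our second main result,
Theorem~\ref{T:main}, says that $A$ has Goldie rank $2^k$ and that
\[
\rk P \in 2^k \Z
\]
for every finitely generated projective $A$-module $P$. Hence $A$ has
zero divisors, has no idempotents other than $0$ and $1$, and is not
Morita equivalent to a domain.

\smallskip

Two comments are in order. The first concerns the origin of our
methods. Reduction modulo $p$ was applied to Goldie ranks by Premet in
\cite{Pr}. The link between restricted representations and the
$K$-theory of partial flag varieties in Section~\ref{S:res} is a
numerical form of the localization theory of Bezrukavnikov, Mirkovi\'c
and Rumynin \cite{BMR1,BMR2}, although our proof needs only Weyl
characters and the linkage principle.

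The second concerns scope. Our examples have infinite global
dimension, so they do not bear on the version of Faith's question for
rings of finite global dimension considered in \cite{St2}. We also do
not know whether an odd prime can divide the ranks of all projective
modules over a simple quotient of $U(\g)$.

\section{Preliminaries} \label{S:prelim}

All modules in this paper are finitely generated.

\subsection{Notation} \label{ss:notn}

Let $G$ be a simply connected semisimple group over $\C$ with Lie
algebra $\g$, and let $U = U(\g)$, with centre $Z(\g)$. We fix a
triangular decomposition $\g = \n^- \oplus \h \oplus \n$, and identify
$\g$ with $\g^*$ by the Killing form. We write $\Phi^+$ for the
positive roots, $\alpha_1,\dots,\alpha_\ell$ for the simple roots,
$\omega_1,\dots,\omega_\ell$ for the fundamental weights, $\rho$ for
their sum and $W$ for the Weyl group. The weight lattice is $\Lambda$,
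and $V(\mu)$ is the simple module with highest weight $\mu$ in the
dominant cone $\Lambda^+$.

For $x \in \h^*$, let $M(x)$ be the Verma module with highest weight
$x-\rho$, and let $\chi_x$ be its central character. Choose a
$W$-invariant symmetric form $(\cdot|\cdot)$ on $\h^*$ that is
positive definite and integer valued on $\Lambda$. Let $\Omega \in
Z(\g)$ be the Casimir element with $\chi_x(\Omega) = (x|x)$.

We order $\C$ lexicographically, first by real part and then by
imaginary part. Each $W$-orbit in $\h^*$ contains a unique $\lambda$
that is {\em dominant}, in the sense that
$\lan\lambda,\alpha_i^\vee\ran \ge 0$ for all $i$. The stabilizer
$W_\lambda$ is generated by the simple reflections indexed by $I = \{i
\mid \lan\lambda,\alpha_i^\vee\ran = 0\}$. We fix a dominant $\lambda$
and a primitive ideal $J$ of $U$ with central character
$\chi_\lambda$, and set $A = U/J$. The ideal $J$ is stable under $G$.

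\subsection{Recollection on ranks and multiplicities} \label{ss:rank}

The ring $A$ is prime Noetherian, so it has a simple Artinian ring of
fractions $\Fract A$. The {\em rank} $\rk N$ of a right $A$-module $N$
is the length of $N \otimes_A \Fract A$. In particular, $\rk A$ is the
Goldie rank, and $\rk A = 1$ if and only if $A$ is a domain.

Let $N$ be a left or right $U$-module with a good filtration $(F_jN)$
for the standard filtration of $U$. The support of $\gr N$ in $\g^*$
is the associated variety $\cV(N)$, and its dimension is $\GK N$. For
$m \ge \GK N$, the {\em multiplicity} $\mult_m N$ is defined by
\[
\dim F_jN = (\mult_m N)\, j^m/m! + O(j^{m-1}).
\]
It is independent of the filtration and additive in exact sequences.
By \cite{BB,Jo3}, the variety $\cV(A)$ is the closure of a nilpotent
orbit $\O$. We set $d = \dim \O = \GK A$.

\begin{Lemma} \label{L:goldie}
Let $N$ be a right $A$-module.
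\begin{enumerate}
\item[(i)] If $\rk N = 0$, then $\cV(N)$ is a proper closed subset of
$\overline\O$.
\item[(ii)] If $N$ is torsion-free and $\rk N = b \rk A$ with $b \in
\Z$, then each of $N$ and $A^b$ embeds in the other with cokernel of
rank zero.
\item[(iii)] We have $\rk N/\rk A = \mult_d N/\mult_d A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\rk N = 0$, then each generator of $N$ is killed by a regular
element $c$, and $\GK A/cA < d$ by \cite[8.3.5]{MR}. This gives (i).
For (ii), identify $N \otimes_A \Fract A$ with $(\Fract A)^b$.
Clearing left denominators in the generators of $N$ embeds $N$ in
$A^b$. Clearing right denominators in the standard basis embeds $A^b$
in $N$. Both sides of (iii) are additive and vanish in rank zero, so
we may assume that $N$ is torsion-free, and then apply (ii) to a
direct sum of $\rk A$ copies of $N$.
\end{proof}

\subsection{Recollection on Goldie rank polynomials} \label{ss:joseph}

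By Duflo's theorem, $J = \Ann L$ for a simple highest weight module
$L$, and $\GK L = d/2$ for any such $L$. Joseph attaches to $J$ a
polynomial $q_J$ on $\h^*$ with $q_J(\lambda) = \rk A$. We use the
following properties, for which see \cite{Jo1,Jo2} and
\cite[Kap.~14]{Ja1}.
\begin{enumerate}
\item[(G1)] There are classes $\Theta(x)$ in the Grothendieck group of
category $\mathcal O$, for $x \in \lambda+\Lambda$, such that
$\Theta(\lambda) = [L]$ and $V \otimes \Theta(x) = \sum_\nu (\dim
V_\nu)\Theta(x+\nu)$ for finite dimensional $V$. The simple modules
occurring in $\Theta(x)$ have central character $\chi_x$ and
Gelfand--Kirillov dimension at most $d/2$. The function $x \mapsto
\mult_{d/2}\Theta(x)$ is a nonzero multiple of $q_J$.
\item[(G2)] The polynomial $q_J$ is homogeneous of degree $|\Phi^+| -
d/2$. If $\lambda \in \Lambda$, then it generates an irreducible
$W$-module that does not occur in polynomials of lower degree. By
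\cite{BV}, this module is special in the sense of Lusztig \cite{Lu}.
\end{enumerate}

\section{Translation bimodules} \label{S:trans}

This section introduces the projective modules $P_\mu$ and computes
their ranks. They represent the usual translation functors, see
\cite{BG,Ja1}. We define them using only $\Omega$, as this makes them
easy to reduce modulo $p$.

\subsection{Definition} \label{ss:def}

For $\nu \in \Lambda$, set $\tau(\nu) = (\lambda+\nu|\lambda+\nu)$.
The next lemma is standard.

\begin{Lemma} \label{L:weights}
Let $\mu \in \Lambda^+$ and let $\nu$ be a weight of $V(\mu)$. Then
$\tau(\nu) = \tau(\mu)$ if and only if $\nu \in W_\lambda\mu$.
\end{Lemma}

\begin{proof}
We have $\tau(\mu)-\tau(\nu) = 2(\lambda|\mu-\nu) +
\big((\mu|\mu)-(\nu|\nu)\big)$, and both summands are nonnegative in
our order on $\C$. So $\tau(\nu) = \tau(\mu)$ if and only if $\nu \in
W\mu$ and $\mu-\nu \in \sum_{i \in I}\Z_{\ge 0}\alpha_i$. These
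conditions hold for $\nu \in W_\lambda\mu$. Conversely, suppose that
they hold. After applying an element of $W_\lambda$, we may assume
that $\lan\nu,\alpha_i^\vee\ran \ge 0$ for $i \in I$. For $i \notin I$
we have $\lan\nu,\alpha_i^\vee\ran \ge \lan\mu,\alpha_i^\vee\ran \ge
0$. Thus $\nu$ is dominant, and $\nu = \mu$.
\end{proof}

The space $V(\mu) \otimes A$ is a $U$-$A$-bimodule that is free over
$A$. The left action of $\Omega$ on it is given by a matrix
$\Omega_\mu \in \End(V(\mu)) \otimes A$. By \cite[Thm.~5.1]{Ko}, this
matrix is killed by $\prod_\nu (t-\tau(\nu))$, where $\nu$ runs over
the weights of $V(\mu)$ with multiplicity. By Lemma~\ref{L:weights},
we can write this polynomial as $(t-\tau(\mu))^a g_\mu(t)$, where
$g_\mu$ is the product over $\nu \notin W_\lambda\mu$ and
$g_\mu(\tau(\mu)) \ne 0$. Choose polynomials $u$ and $v$ with
\begin{equation} \label{e:bezout}
u(t)(t-\tau(\mu))^a + v(t)g_\mu(t) = 1.
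\end{equation}
Then $E_\mu = v(\Omega_\mu)g_\mu(\Omega_\mu)$ is an idempotent, and it
commutes with the left action of $U$.

\begin{Definition} \label{D:trans}
The {\em translation bimodule} $P_\mu$ is $E_\mu(V(\mu) \otimes A)$.
For a left $A$-module $M$, we write $T_\mu M = P_\mu \otimes_A M$.
\end{Definition}

Thus $P_\mu$ is a projective right $A$-module, and $T_\mu M =
E_\mu(V(\mu) \otimes M)$ is the generalized $\tau(\mu)$-eigenspace of
$\Omega$ on $V(\mu) \otimes M$.

\subsection{Ranks of translation bimodules} \label{ss:transrank}

The rank of $P_\mu$ can be read off from its effect on a single
module.

\begin{Proposition} \label{P:ratio}
Let $M$ be a nonzero left $A$-module with $\GK M = m$. Suppose that
every $m$-dimensional component of $\cV(M)$ meets $\O$. Then
\[
\frac{\rk P_\mu}{\rk A} = \frac{\mult_m T_\mu M}{\mult_m M}.
\]
\end{Proposition}

\begin{proof}
Let $a = \rk A$ and $b = \rk P_\mu$. By Lemma~\ref{L:goldie}, there
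are embeddings $P_\mu^a \to A^b$ and $A^b \to P_\mu^a$ whose cokernels
have associated varieties inside a proper closed subset $Y$ of
$\overline\O$. For a point $\zeta \in \O$, the condition $g\zeta
\notin Y$ holds on a dense open subset of $G$. So there is $g \in G$
with $\dim(g\cV(M) \cap Y) < m$. Twisting by an element of $G$
commutes with $T_\mu$ and preserves multiplicities. Hence we may
assume that $\dim(\cV(M) \cap Y) < m$.

For a right $A$-module $N$, good filtrations of $N$ and $M$ give a
tensor product filtration of the vector space $N \otimes_A M$. Its
associated graded space is a quotient of $\gr N \otimes_{S(\g)} \gr
M$. The number
\[
h(N) = \limsup_{j \to \infty}\; m!\, j^{-m} \dim F_j(N \otimes_A M)
\]
is independent of the good filtrations. We have $h(A^b) = b\mult_m M$.
We also have $h(P_\mu^a) = a\mult_m T_\mu M$, because the spaces
$E_\mu(V(\mu) \otimes F_jM)$ form a good filtration of $T_\mu M$.

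Suppose that $N' \subseteq N$ and $\cV(N/N') \subseteq Y$, and give
$N'$ and $N/N'$ the induced filtrations. The cokernel of $\gr(N'
\otimes_A M) \to \gr(N \otimes_A M)$ is a quotient of $\gr(N/N')
\otimes_{S(\g)} \gr M$, whose support has dimension less than $m$.
Summing over degrees up to $j$, we get
\[
\dim F_j(N \otimes_A M) \le \dim F_j(N' \otimes_A M) + O(j^{m-1}),
\]
so $h(N) \le h(N')$. Our two embeddings therefore give $h(A^b) =
h(P_\mu^a)$, which is the required equality.
\end{proof}

\begin{Theorem} \label{T:orbit}
For $\mu \in \Lambda^+$, we have $\rk P_\mu = \sum_{x \in
W_\lambda(\lambda+\mu)} q_J(x)$.
\end{Theorem}

\begin{proof}
Let $L$ be as in \S\ref{ss:joseph}. Then $\cV(L) \subseteq \n \cap
\overline\O$, and $\dim(\n \cap \O') = \frac12\dim\O'$ for every
nilpotent orbit $\O'$, see \cite{Jo2}. So Proposition~\ref{P:ratio}
applies to $L$. By (G1) and Lemma~\ref{L:weights}, we have $[T_\mu L]
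= \sum_{\nu \in W_\lambda\mu}\Theta(\lambda+\nu)$. Taking
multiplicities gives
\[
\frac{\rk P_\mu}{\rk A} = \sum_{\nu \in W_\lambda\mu}
\frac{q_J(\lambda+\nu)}{q_J(\lambda)},
\]
and $q_J(\lambda) = \rk A$.
\end{proof}

\section{Restricted representations} \label{S:res}

The aim of this section is Proposition~\ref{P:span}. We prepare for it
in \S\ref{ss:ktheory} with some facts about the $K$-theory of partial
flag varieties.

\subsection{Recollection on $K$-theory} \label{ss:ktheory}

Let $\cR = \Z[\Lambda]^{W_\lambda}$, and let $\epsilon : \Z[\Lambda]
\to \Z$ be the augmentation. Let $\cK$ be the quotient of $\cR$ by the
ideal generated by all $f - \epsilon(f)$ with $f \in \Z[\Lambda]^W$.
Weyl's dimension polynomial
\[
\Delta(x) = \prod_{\alpha \in \Phi^+}
\lan x,\alpha^\vee\ran/\lan\rho,\alpha^\vee\ran
\]
extends to an additive map $\Delta : \Z[\Lambda] \to \Z$ by
$\Delta(e^x) = \Delta(x)$.

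Let $X_I$ be the partial flag variety whose Levi subgroup has Weyl
group $W_\lambda$. Since $G$ is simply connected, the formation of
homogeneous vector bundles gives an isomorphism $\cK \cong K_0(X_I)$,
see \cite{Pa,Ste}. The Euler characteristic of $f \in \cR$ is
$\Delta(e^\rho f)$. This has the following consequences.
\begin{enumerate}
\item[(K1)] The group $\cK$ is free of finite rank, and the pairing
$\lan f,f'\ran = \Delta(e^\rho ff')$ on it is perfect. Indeed, its
matrix for the bases given by the Schubert varieties and the opposite
Schubert varieties is unitriangular.
\item[(K2)] For $f \in \cR$, the element $f - \epsilon(f)$ is
nilpotent in $\cK$.
\item[(K3)] For a prime $p$, the Adams operation $\psi_p : e^\nu
\mapsto e^{p\nu}$ induces an automorphism of $\cK[1/p]$. Indeed, the
Chern character shows that its eigenvalues are powers of $p$.
\end{enumerate}
For $\mu \in \Lambda$, we write $m_\mu = \sum_{\nu \in W_\lambda\mu}
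e^\nu \in \cR$.

\begin{Lemma} \label{L:sigma}
There is a finite subset $\Sigma$ of $\Lambda^+$ such that the $m_\mu$
with $\mu \in \Sigma$ span $\cK$.
\end{Lemma}

\begin{proof}
Let $\cK'$ be the span of the $m_\mu$ with $\mu \in \Lambda^+$, and
let $\eta = \sum_{i \notin I}\omega_i$. Since $e^\eta m_\mu =
m_{\mu+\eta}$, the group $\cK'$ is stable under $e^\eta$. By (K2), the
element $e^{-\eta}$ of $\cK$ is an integer polynomial in $e^\eta$, so
$\cK'$ is also stable under $e^{-\eta}$. Now $\cR$ is spanned by the
$m_\nu$ with $\lan\nu,\alpha_i^\vee\ran \ge 0$ for $i \in I$, and for
such $\nu$ we have $\nu + j\eta \in \Lambda^+$ when $j$ is large.
Hence $\cK' = \cK$, and finitely many $m_\mu$ suffice by (K1).
\end{proof}

We fix such a set $\Sigma$ from now on.

\subsection{Dimensions of translations} \label{ss:dims}

Let $\g_\Z$ be a Chevalley form of $\g$, and choose generators
$z_1,\dots,z_\ell$ of $Z(\g)$ that are defined over $\Q$. For a prime
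$p$, let $\F$ be an algebraic closure of $\F_p$, and indicate base
change to $\F$ by a subscript. We call $p$ {\em large} if:
\begin{enumerate}
\item[(i)] $p$ is good for $G$, and the Killing form of $\g_\F$ is
nondegenerate;
\item[(ii)] $\Omega$ and the $z_i$ lie in $U(\g_\Z) \otimes \Z_{(p)}$;
and
\item[(iii)] the polynomials $x \mapsto \chi_x(z_i)$, reduced modulo
$p$, separate the $W$-orbits in $\h_\F^* = \Lambda \otimes \F$.
\end{enumerate}
All but finitely many primes are large.

Let $p$ be large, let $\u$ be the restricted enveloping algebra of
$\g_\F$, and let $G_0(\u)$ be the Grothendieck group of $\u$-modules.
It has a basis given by the simple $G_\F$-modules $L_\F(\eta)$ with
restricted highest weight $\eta$, see \cite[II.3.15]{Ja3}. Suppose
that $\lambda_0 \in \Lambda$ is fixed by $W_\lambda$, and that
\begin{equation} \label{e:sep}
(\lambda_0+\nu|\lambda_0+\nu) \not\equiv
(\lambda_0+\mu|\lambda_0+\mu) \pmod p
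\end{equation}
whenever $\mu \in \Sigma$ and $\nu \notin W_\lambda\mu$ is a weight of
$V(\mu)$. Let $G_0(\u)_{\lambda_0}$ be the span of the basis elements
$[L_\F(\eta)]$ with $\eta+\rho \in W\lambda_0 + p\Lambda$.

For $\mu \in \Sigma$, let $V(\mu)_\F$ be the Weyl module. For a
$\u$-module $M$, we define $\delta_\mu(M)$ to be the dimension of the
generalized eigenspace of $\Omega$ on $V(\mu)_\F \otimes M$ with
eigenvalue $(\lambda_0+\mu|\lambda_0+\mu)$. This gives a homomorphism
$\delta_\mu : G_0(\u) \to \Z$.

\begin{Proposition} \label{P:span}
Let $\phi : G_0(\u) \to \Z$ be a homomorphism. Then there are $a_\mu
\in \Z[1/p]$ such that $\phi = \sum_{\mu \in \Sigma} a_\mu\delta_\mu$
on $G_0(\u)_{\lambda_0}$.
\end{Proposition}

\begin{proof}
For $x \in \Lambda$, consider the Weyl character
\[
s(x) = \frac{\sum_{w \in W}\sgn(w)e^{wx}}
{\sum_{w \in W}\sgn(w)e^{w\rho}}.
\]
We view it as a virtual $G_\F$-module, of dimension $\Delta(x)$, and
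write $[x]$ for its restriction to $G_0(\u)$. Define an additive map
\[
\Psi : \Z[\Lambda] \to G_0(\u), \qquad
e^\gamma \mapsto [\lambda_0 + p\gamma].
\]
By the linkage principle \cite[II.6]{Ja3}, the character of
$L_\F(\eta)$ is an integer combination of $s(x)$ with $x \in
W(\eta+\rho) + p\Lambda$. As $s(wx) = \sgn(w)s(x)$, the image of
$\Psi$ contains $G_0(\u)_{\lambda_0}$.

We first show that $\Psi$ can be replaced by a map defined on $\cK$.
Write $\alt = \sum_{w \in W_\lambda}\sgn(w)w$. Since $W_\lambda$ fixes
$\lambda_0$, we have $\Psi(\alt g) = |W_\lambda|\Psi(g)$ for $g \in
\Z[\Lambda]$. Weyl's character formula for the Levi subgroup gives $f
\in \cR$ with $\alt g = \alt(e^\rho)f = \alt(e^\rho f)$. As $G_0(\u)$
is torsion-free, it follows that $\Psi(g) = \Psi(e^\rho f)$. Thus the
map
\[
\Psi' : \cR \to G_0(\u), \qquad f \mapsto \Psi(e^\rho f)
\]
has the same image as $\Psi$. For $h = \sum h_\nu e^\nu \in
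\Z[\Lambda]^W$, we have $\psi_p(h)s(x) = \sum h_\nu s(x+p\nu)$, and
$\psi_p(h)$ is the character of a virtual Frobenius twist, on which
$\g_\F$ acts trivially. Hence $\Psi(hg) = \epsilon(h)\Psi(g)$, and
$\Psi'$ factors through $\cK$.

Next we compute $\delta_\mu\Psi'$. The product of $s(x)$ with the
character of $V(\mu)$ is $\sum_\nu (\dim V(\mu)_\nu)s(x+\nu)$. Each
nonzero $s(y)$ is, up to sign, the character of a Weyl module on which
$\Omega$ acts by $(y|y)$. So \eqref{e:sep} gives
\[
\delta_\mu([x]) = \sum_{\nu \in W_\lambda\mu}\Delta(x+\nu)
\qquad \text{for } x \in \lambda_0 + p\Lambda.
\]
Therefore, $\delta_\mu\Psi'(f) = \Delta(e^{p\rho}e^{\lambda_0}m_\mu
\psi_p(f))$ for $f \in \cR$. Let $S = \alt(e^{p\rho})/\alt(e^\rho) \in
\cR$. It is the character of the irreducible module of the Levi
subgroup with highest weight $(p-1)\rho$, so $\epsilon(S)$ is a power
of $p$. Since $\Delta(\alt g) = |W_\lambda|\Delta(g)$, we may replace
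$e^{p\rho}$ by $e^\rho S$ in the last formula, and we obtain
\[
\delta_\mu\Psi'(f) = \lan m_\mu,\; Se^{\lambda_0}\psi_p(f)\ran.
\]

By (K2) and (K3), the map $f \mapsto Se^{\lambda_0}\psi_p(f)$ is an
automorphism of the $\Z[1/p]$-module $\cK[1/p]$. By (K1) and
Lemma~\ref{L:sigma}, the functions $\delta_\mu\Psi'$ with $\mu \in
\Sigma$ thus span $\operatorname{Hom}(\cK,\Z[1/p])$ over $\Z[1/p]$.
Writing $\phi\Psi'$ in terms of them proves the proposition.
\end{proof}

\section{Ranks of projective modules} \label{S:ranks}

In this section we show that the $P_\mu$ account for the ranks of all
projective modules. Throughout, $P = EA^r$ is a projective right
$A$-module, where $E \in \Mat_r(A)$ is an idempotent. We write $\cE$
for the finite set of idempotent matrices consisting of $1 \in A$, the
matrix $E$, and the $E_\mu$ for $\mu \in \Sigma$. For $E' \in \cE$, we
write $r'$ for its size.

\subsection{Reduction modulo $p$} \label{ss:red}

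For a subring $R$ of $\C$, put $U_R = U(\g_\Z) \otimes R$, $J_R = J
\cap U_R$ and $A_R = U_R/J_R \subseteq A$. We choose $R$ to be
finitely generated, with the following properties.
\begin{enumerate}
\item[(R1)] $R$ contains the numbers $\lan\lambda,\alpha_i^\vee\ran$,
the inverses of the primes that are not large, and the inverses of
$\tau(\mu)-\tau(\nu)$ for $\mu \in \Sigma$ and $\nu \notin
W_\lambda\mu$ a weight of $V(\mu)$.
\item[(R2)] $J_R$ generates $J$ as a left ideal, so that $A_R
\otimes_R \C = A$.
\item[(R3)] The entries of $E$ lie in $A_R$, and the polynomials in
\eqref{e:bezout} lie in $R[t]$ for $\mu \in \Sigma$. Thus $E_\mu$ has
entries in $A_R$, for a basis of the Weyl lattice of $V(\mu)$.
\item[(R4)] For each $E' \in \cE$, the successive quotients of the
filtration of $E'A_R^{r'}$ by the submodules $E'(F_jA_R)^{r'}$ are
free over $R$.
\end{enumerate}
The first three conditions are met by adjoining finitely many elements
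to $\Z$. The last is then achieved by inverting one more element, by
generic freeness \cite[Thm.~14.4]{Ei} for graded modules over
$S(\g_\Z) \otimes R$.

There are homomorphisms $R \to \F_p$ for infinitely many primes $p$.
This is because $R \otimes \Q$ has a number field as a quotient, and
infinitely many primes split completely in that field. Fix one such
homomorphism, and put $A_\F = A_R \otimes_R \F$. The prime $p$ is
large, and (R4) gives
\begin{equation} \label{e:samemult}
\mult_d(E'A_\F^{r'}) = \mult_d(E'A^{r'}) \qquad \text{for } E' \in
\cE.
\end{equation}
Similarly, $\gr A_\F$ has the same Hilbert function as $\gr A$. The
ideal $J_R$ is stable under the divided powers of the adjoint action
of the root vectors, so the kernel of $U(\g_\F) \to A_\F$ is stable
under $G_\F$.

Let $\lambda_0 = \sum n_i\omega_i \in \Lambda$, where $n_i$ reduces to
the image of $\lan\lambda,\alpha_i^\vee\ran$ in $\F_p$, and $n_i = 0$
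for $i \in I$. Then $\lambda_0$ is fixed by $W_\lambda$, and it
satisfies \eqref{e:sep} by (R1). Each $z_i$ acts on $A_\F$ by the
scalar $\chi_{\lambda_0}(z_i)$. So the class of a simple restricted
$A_\F$-module lies in $G_0(\u)_{\lambda_0}$.

For $E' \in \cE$ and a finite dimensional left $A_\F$-module $M$, we
define
\[
\phi_{E'}(M) = \dim E'M^{r'}.
\]
This is additive in exact sequences. Reducing \eqref{e:bezout} modulo
$p$, we see that
\begin{equation} \label{e:phidelta}
\phi_{E_\mu}(M) = \delta_\mu(M)
\end{equation}
when $\mu \in \Sigma$ and $M$ is restricted.

\subsection{A virtual module} \label{ss:virtual}

We now construct a virtual restricted module on which the functions
$\phi_{E'}$ measure rank. By Noether normalization, there are
$x_1,\dots,x_d \in \g_\F$ such that $\gr A_\F$ is finite over the
polynomial ring $\F[x_1,\dots,x_d]$. The elements $y_i = x_i^p -
x_i^{[p]}$ are central in $U(\g_\F)$ and have symbols $x_i^p$. Hence
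$A_\F$ is finite over the polynomial ring $B = \F[y_1,\dots,y_d]$.
Comparing Hilbert functions, we obtain
\begin{equation} \label{e:Brank}
\operatorname{rank}_B N = p^d \mult_d N
\end{equation}
for every right $A_\F$-module $N$.

\begin{Lemma} \label{L:restricted}
A simple $A_\F$-module that is killed by $y_1,\dots,y_d$ is
restricted.
\end{Lemma}

\begin{proof}
Recall that the $p$-character $\zeta \in \g_\F^*$ of a simple module
is defined by the condition that $x^p - x^{[p]}$ acts by $\zeta(x)^p$.
Let $Y$ be the set of $p$-characters of simple $A_\F$-modules; it is
stable under $G_\F$.

We claim that $Y$ consists of nilpotent elements. Up to conjugacy,
$\zeta \in Y$ vanishes on $\n_\F$, and the corresponding simple module
has a highest weight vector, see \cite[\S6]{Ja2}. Its weight $\eta \in
\h_\F^*$ satisfies $\eta(h_i)^p - \eta(h_i) = \zeta(h_i)^p$ for the
simple coroots $h_i$. The action of $z_1,\dots,z_\ell$ shows that
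$\eta+\rho$ is $W$-conjugate to the reduction of $\lambda_0$. So
$\eta(h_i) \in \F_p$, and $\zeta$ vanishes on a Borel subalgebra. This
proves the claim.

Nilpotent orbits are stable under scaling, see \cite[2.10]{Ja4}.
Therefore, the subset of $Y$ on which $x_1,\dots,x_d$ vanish is stable
under scaling. It is also finite, because $A_\F/(y_1,\dots,y_d)$ is
finite dimensional. Hence its only element is $0$.
\end{proof}

The Koszul homology groups $H_i(y;A_\F)$ of the sequence $y =
(y_1,\dots,y_d)$ are finite dimensional left $A_\F$-modules, killed by
the $y_j$. By Lemma~\ref{L:restricted}, their composition factors are
restricted. Taking composition factors, we can thus define
\[
\xi = \sum_i (-1)^i [H_i(y;A_\F)] \in G_0(\u)_{\lambda_0}.
\]
It is an integer combination of classes of simple $A_\F$-modules, so
$\phi_{E'}(\xi)$ makes sense.

\begin{Lemma} \label{L:xi}
There is a nonzero constant $\kappa$ such that $\phi_{E'}(\xi) =
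\kappa \rk(E'A^{r'})$ for all $E' \in \cE$.
\end{Lemma}

\begin{proof}
As the $y_j$ are central, we have $E'H_i(y;A_\F)^{r'} =
H_i(y;E'A_\F^{r'})$. The Euler characteristic of the Koszul homology
of a $B$-module is its rank. So \eqref{e:Brank} and \eqref{e:samemult}
give
\[
\phi_{E'}(\xi) = \operatorname{rank}_B(E'A_\F^{r'}) =
p^d\mult_d(E'A^{r'}).
\]
By Lemma~\ref{L:goldie}(iii), we can take $\kappa = p^d\mult_d A/\rk
A$.
\end{proof}

\subsection{The group of ranks} \label{ss:group}

The pieces can now be put together.

\begin{Theorem} \label{T:ranks}
Let $J$ be a primitive ideal of $U(\g)$ with central character
$\chi_\lambda$, where $\lambda$ is dominant. The subgroup of $\Z$
generated by the ranks of the projective right $U(\g)/J$-modules is
generated by the numbers
\[
\rk P_\mu = \sum_{x \in W_\lambda(\lambda+\mu)} q_J(x),
\qquad \mu \in \Lambda^+.
\]
\end{Theorem}

\begin{proof}
Let $\Gamma \subseteq \Z$ be generated by the $\rk P_\mu$. In view of
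Theorem~\ref{T:orbit}, we have to show that $\rk P \in \Gamma$.

Define $\phi : G_0(\u) \to \Z$ to be $\phi_E$ on the simple
$\u$-modules that are $A_\F$-modules, and zero on the other simple
$\u$-modules. Let $a_\mu \in \Z[1/p]$ be as in
Proposition~\ref{P:span}. Evaluating on $\xi$ and using
\eqref{e:phidelta}, we get $\phi_E(\xi) = \sum_{\mu \in \Sigma}
a_\mu\phi_{E_\mu}(\xi)$. By Lemma~\ref{L:xi}, this says that
\[
\rk P = \sum_{\mu \in \Sigma} a_\mu \rk P_\mu.
\]
So the order of $\rk P$ in $\Z/\Gamma$ is a power of $p$. This holds
for infinitely many primes $p$, and hence $\rk P \in \Gamma$.
\end{proof}

\section{Simple quotients in type $C$} \label{S:typeC}

In this section $\g = \sp_{2n}$, where $n = 2k+1$ and $k \ge 1$. We
realize our maximal ideal as the annihilator of a generalized Verma
module in \S\ref{ss:ideal}, and compute its Goldie rank in
\S\ref{ss:goldierank}. Theorem~\ref{T:ranks} is applied in
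\S\ref{ss:main}.

\subsection{A maximal ideal} \label{ss:ideal}

We use the usual coordinates $\h^* = \C^n$, with simple roots
$\varepsilon_i - \varepsilon_{i+1}$ and $2\varepsilon_n$. Then
$\Lambda = \Z^n$, and $W$ is the group of signed permutations. We take
\[
\lambda = (1,1,\dots,1),
\]
so that $W_\lambda = S_n$. Let $\p$ be the standard parabolic
subalgebra whose Levi factor $\l \cong \mathfrak{gl}_2^{\oplus k}
\oplus \sp_2$ has simple roots $\varepsilon_{2i-1}-\varepsilon_{2i}$,
for $1 \le i \le k$, and $2\varepsilon_n$. The corresponding partial
flag variety $X$ has dimension $m = n^2-k-1$. The dimension polynomial
of $\l$ is
\[
\Delta_\l(x) = x_n\prod_{i=1}^k (x_{2i-1}-x_{2i}).
\]
Let $w \in W$ change the signs of the coordinates $x_2,x_4,\dots,
x_{2k}$. Let $F$ be the simple $\l$-module with highest weight
$w\lambda-\rho$, which has dimension $\Delta_\l(w\lambda) = 2^k$. We
define
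\[
M = U \otimes_{U(\p)} F, \qquad J = \Ann M, \qquad A = U/J.
\]
Then $\cV(M) = \p^\perp$ is irreducible of dimension $m$, and $\mult_m
M = 2^k$. The Richardson orbit of $\p$ has dimension $2m$ and Jordan
type $(n,n)$. Indeed, it is obtained from the partition $(1,1)$ by
adding $2$ to both parts $k$ times, see \cite[\S7.3]{CM}.

\begin{Lemma} \label{L:maximal}
The module $M$ is simple, the orbit $\O$ is the Richardson orbit of
$\p$, and $J$ is a maximal ideal.
\end{Lemma}

\begin{proof}
A composition factor of $M$ has highest weight $x-\rho$, where $x \in
W\lambda = \{\pm1\}^n$. It is locally finite for $\l$, so $x_{2i-1} >
x_{2i}$ for $i \le k$, and $x_n > 0$. This forces $x = w\lambda$. The
corresponding weight space of $M$ has dimension one, so $M$ is simple.
Therefore, $J$ is primitive and $d = 2m$. Since $\overline\O$ contains
$G \cdot \p^\perp$, we see that $\O$ is the Richardson orbit.

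Let $J'$ be a maximal ideal containing $J$, and let $\sigma$ be the
$W$-module generated by $q_{J'}$. The average of $q_{J'}$ over $S_n$
takes the nonzero value $\rk U/J'$ at $\lambda$, so $\sigma$ has a
nonzero $S_n$-fixed vector. The irreducible $W$-modules with such a
vector are those spanned by the squarefree monomials of a given degree
$j$, for $0 \le j \le n$. This module has bipartition $((n-j),(j))$
and first occurs in degree $j$. For $j \ge 1$ its symbol has rows
$(0,n-j+1)$ and $(j)$, so it is special only if $j \le n-j+1$, see
\cite{Lu}. Now (G2) gives $\deg q_{J'} \le k+1$, and thus $\GK U/J'
\ge 2m$. A proper quotient of $A$ has Gelfand--Kirillov dimension less
than $2m$, so $J' = J$.
\end{proof}

\subsection{The Goldie rank} \label{ss:goldierank}

Goldie ranks for integral central characters in classical types are
determined in \cite{Lo2}. In our case there is a direct argument,
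based on the following consequence of Losev's work on finite
$W$-algebras. Recall that a {\em Harish-Chandra bimodule} is a
finitely generated $U$-bimodule on which the adjoint action of $\g$ is
locally finite.

\begin{Lemma} \label{L:hc}
A Harish-Chandra bimodule that is killed by $J$ on both sides is a
direct sum of copies of $A$.
\end{Lemma}

\begin{proof}
Let $\cW$ be the finite $W$-algebra of $\O$, and let $C$ be the
centralizer in $G$ of an $\mathfrak{sl}_2$-triple for $\O$. As $n$ is
odd, $C \cong \mathrm{Sp}_2$ is connected. By \cite[Thm.~1.3.1]{Lo1},
there is an exact functor $H \mapsto H_\dagger$ from Harish-Chandra
bimodules supported on $\overline\O$ to finite dimensional
$C$-equivariant $\cW$-bimodules. It is compatible with annihilators,
sends $A$ to $\cW/J_\dagger$, and becomes fully faithful on the
quotient by the bimodules supported on $\overline\O \setminus \O$.
Since $C$ is connected, \cite[Thm.~1.2.2]{Lo1} and the discussion
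preceding it show that $J_\dagger$ is primitive. So $A_\dagger$ is a
matrix algebra.

Let $H$ be as in the statement. Then $H_\dagger$ is a bimodule over
this matrix algebra, and so is isomorphic to $A_\dagger^s$ for some
$s$. The isomorphism is $C$-equivariant, because $C$ is connected and
its Lie algebra acts by commutators with elements of $\cW$. Hence $H
\cong A^s$ in the quotient category.

Since $A$ is simple, a nonzero subquotient of $H$ or $A^s$ is faithful
as a left $A$-module. It is also finitely generated on the right, so
$A$ embeds as a left module in a finite direct sum of copies of it.
Thus its support is all of $\overline\O$. It follows that the
isomorphism in the quotient category is an isomorphism of bimodules.
\end{proof}

\begin{Proposition} \label{P:goldie}
We have $\rk A = 2^k$.
\end{Proposition}

\begin{proof}
For homogeneous vector bundles $\cF_1$ and $\cF_2$ on $X$, let
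$D(\cF_1,\cF_2)$ be the space of global differential operators from
$\cF_1$ to $\cF_2$. We begin by finding its multiplicity, as in
\cite{BB}. The order filtration on the sheaf of such operators has
quotients $\mathcal G_j = S^jT_X \otimes \cF_1^* \otimes \cF_2$. The
moment map $T^*X \to \overline\O$ is proper and generically finite. So
each $\bigoplus_j H^i(X,\mathcal G_j)$ is a finitely generated
$S(\g)$-module. For $i > 0$ its support has dimension less than $d$,
and for $i = 0$ its multiplicity is
$c\operatorname{rank}\cF_1\operatorname{rank}\cF_2$, where $c > 0$
depends only on $X$.

In particular, $D(\cF_1,\cF_2)$ is a Harish-Chandra bimodule and its
order filtration is good. The spectral sequence of the filtered sheaf
shows that the dimension of its $j$th term lies between $\sum_{i \le
j}(h^0(\mathcal G_i) - h^1(\mathcal G_i))$ and $\sum_{i \le j}
h^0(\mathcal G_i)$. Therefore,
\begin{equation} \label{e:diffmult}
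\mult_d D(\cF_1,\cF_2) =
c\operatorname{rank}\cF_1\operatorname{rank}\cF_2.
\end{equation}

Let $x_0 \in X$ be the point corresponding to $\p$. Let $\cF$ be the
homogeneous bundle such that $\cF \otimes \omega_X^{-1}$ has fibre $F$
at $x_0$, and put $D = D(\cF,\cF)$. The local cohomology group
$H^m_{x_0}(X,\cF)$ is isomorphic to $M$ as a $U$-module. Restriction
to an open cell containing $x_0$ embeds $D$ in the ring of $2^k \times
2^k$ matrices over a Weyl algebra. This ring is simple and acts on
$H^m_{x_0}(X,\cF)$, so $D$ acts faithfully on $M$. Hence the kernel of
$U \to D$ is $J$, and $D^G$ embeds in $\End_U(M) = \C$. By
Lemma~\ref{L:hc}, we have $D \cong A^s$, and taking $G$-invariants
gives $s = 1$.

Now $N = D(\cF,\mathcal O_X)$ is a right $A$-module. By
\eqref{e:diffmult}, we have $\mult_d A = 4^kc$ and $\mult_d N = 2^kc$.
So Lemma~\ref{L:goldie}(iii) gives $\rk A = 2^k\rk N \ge 2^k$. On the
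other hand, by the Faith--Utumi theorem \cite[\S3.2]{MR}, $A$ contains
a nilpotent element of index $\rk A$. As $A$ embeds in a $2^k \times
2^k$ matrix ring over a division ring, we have $\rk A \le 2^k$.
\end{proof}

\subsection{Main theorem} \label{ss:main}

It remains to compute the ranks of the translation bimodules.

\begin{Lemma} \label{L:even}
For $\mu \in \Lambda^+$, we have
\[
\rk P_\mu = \sum_{x \in S_n(\lambda+\mu)}
x_n\prod_{i=1}^k(x_{2i-1}+x_{2i})
= 2^k\sum_{x \in S_n(\lambda+\mu)} x_2x_4\cdots x_{2k}x_n.
\]
\end{Lemma}

\begin{proof}
For $x \in \Lambda$, let $\Theta_\p(x) = \sum_v \sgn(v)[M(vx)]$, where
$v$ runs over the Weyl group of $\l$. This is either zero or, up to
sign, the class of a generalized Verma module, and $\mult_m
\Theta_\p(x) = \Delta_\l(x)$. We have $[M] = \Theta_\p(w\lambda)$. As
the weights of $V(\mu)$ are $W$-invariant,
\[
[V(\mu) \otimes M] = \sum_\nu (\dim V(\mu)_\nu)\,
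\Theta_\p(w(\lambda+\nu)).
\]
The element $\Omega$ acts by $\tau(\nu)$ on the term indexed by $\nu$.
So Lemma~\ref{L:weights} gives
\[
\mult_m T_\mu M = \sum_{x \in S_n(\lambda+\mu)}\Delta_\l(wx).
\]
Since $\cV(M)$ is irreducible and meets $\O$, we can apply
Proposition~\ref{P:ratio}. As $\rk A = 2^k = \mult_m M$, we obtain the
first equality. For the second, expand the product into $2^k$
monomials. These are conjugate under $S_n$, so they all have the same
sum over an $S_n$-orbit.
\end{proof}

\begin{Theorem} \label{T:main}
Let $k \ge 1$, and let $A$ be the quotient of $U(\sp_{4k+2})$ by the
maximal ideal with central character $\chi_{(1,\dots,1)}$. Then $A$ is
a simple Noetherian algebra of Goldie rank $2^k$, and:
\begin{enumerate}
\item[(i)] every projective right $A$-module has rank divisible by
$2^k$;
\item[(ii)] $A$ has zero divisors, and its only idempotents are $0$
and $1$;
\item[(iii)] every ring that is Morita equivalent to $A$ has Goldie
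rank divisible by $2^k$, and in particular is not a domain; and
\item[(iv)] $A$ has infinite global dimension.
\end{enumerate}
\end{Theorem}

\begin{proof}
Each central character belongs to a unique maximal ideal, see
\cite[Kap.~5]{Ja1}. So the first assertion is given by
Lemma~\ref{L:maximal} and Proposition~\ref{P:goldie}. Part (i) follows
from Theorem~\ref{T:ranks} and Lemma~\ref{L:even}.

The ring $A$ has zero divisors because $\rk A > 1$. If $E \in A$ were
an idempotent other than $0$ and $1$, then $EA$ would be projective of
rank strictly between $0$ and $2^k$. This contradicts (i), and proves
(ii).

A ring that is Morita equivalent to $A$ has the form $\End_A(P)$ for a
nonzero projective module $P$. Its ring of fractions is $\End_{\Fract
A}(P \otimes_A \Fract A)$, so its Goldie rank is $\rk P$. This gives
(iii).

Finally, a uniform right ideal of $A$ has rank one. By (i), it cannot
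have a finite resolution by finitely generated projective modules, and
(iv) follows.
\end{proof}

\begin{Example}
For $k = 1$, the proof of Proposition~\ref{P:goldie} identifies $A$
with the ring of differential operators on a rank two bundle over the
Grassmannian of isotropic planes in $\C^6$. The polynomial in
Lemma~\ref{L:even} is $x_3(x_1+x_2)$. For $\mu = (1,0,0)$, its values
on the orbit of $\lambda+\mu$ are $3$, $3$ and $4$. Thus $P_\mu$ has
even rank $10$, although two of the three terms are odd.
\end{Example}

\end{document}
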